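# The Lam–Postnikov–Pylyavskyy inequalities hold in quantum cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full Lam–Postnikov–Pylyavskyy family of Schur log-concavity inequalities in the quantum cohomology of every Grassmannian, equivalently in every type A fusion ring. They follow from a stronger structure theorem: when $\lambda+\mu$ and $\nu$ are fixed, the coefficient $N_{\lambda\mu}^\nu$ is a sum of indicator functions of centrally symmetric alcoved polyhedra in $\lambda-\mu$. Along the way we attach an explicit level to each of Speyer's skeps and show that the skeps of level at most $k$ count the level $k$ fusion coefficients.

## 1. Introduction

### 1.1. The coefficients

Fix $n\ge2$ and $k\ge1$, and put
$$\mathcal A=\{\lambda\in\mathbb Z^n:\ \lambda_1\ge\dots\ge\lambda_n\ge\lambda_1-k\},\qquad |\lambda|=\lambda_1+\dots+\lambda_n .$$
Extend each $\lambda$ to a cylindric loop by $\lambda_{a+n}=\lambda_a-k$. Write $\mu\prec\lambda$ if $\lambda_a\ge\mu_a\ge\lambda_{a+1}$ for all $a\in\mathbb Z$.

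The ring $R=QH^*(\mathrm{Gr}(n,n+k))[q^{-1}]$ has a $\mathbb Z$-basis $\{s_\lambda\}_{\lambda\in\mathcal A}$. Here $s_\lambda$ is the Schubert class $\sigma_\lambda$ if $\lambda$ is a partition in the $n\times k$ box, and $q\,s_\lambda=s_{\tilde\lambda}$ with $\tilde\lambda_a=\lambda_{a-1}+1$. Define
$$s_\lambda s_\mu=\sum_{\nu\in\mathcal A}N_{\lambda\mu}^\nu\, s_\nu .$$

These coefficients vanish unless $|\nu|=|\lambda|+|\mu|$. They are the three-point Gromov–Witten invariants of the Grassmannian, and also the level $k$ fusion coefficients of $\mathfrak{sl}_n$ [KS]. Korff and Palazzo [KP] showed that they are the structure constants of the coalgebra of cylindric Schur functions. For fixed weights and large $k$ they are the Littlewood–Richardson coefficients of $GL_n$.

We use two standard facts about $R$ [Ber, Po]. The quantum Giambelli formula expresses every Schubert class as a polynomial in $\sigma_1,\dots,\sigma_k$. The quantum Pieri rule says that
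$$\sigma_r\,s_\mu=\sum_{\mu\prec\lambda,\ |\lambda|-|\mu|=r}s_\lambda\qquad(0\le r\le k).\tag{1}$$
For $X,Y\in R$, write $X\ge Y$ if $X-Y$ has nonnegative coefficients in the basis $\{s_\nu\}$.

### 1.2. Previous results

**Inequalities.** Lam, Postnikov and Pylyavskyy [LPP] proved several Schur positivity inequalities for ordinary Schur functions, including conjectures of Okounkov and of Fomin–Fulton–Li–Poon. Their general conjecture, stated in [DP], says that $s_\lambda s_\mu$ increases when $\lambda+\mu$ is split more evenly along every root. Speyer [Sp] proved it in 2026, using a new model for Littlewood–Richardson coefficients called *skeps*.

These results concern the classical ring. They do not pass formally to $R$, because the map from symmetric functions to $R$ sends some Schur functions to negatives of basis elements.

**Positive formulas.** Buch, Kresch, Purbhoo and Tamvakis [BKPT] proved a puzzle rule for $N_{\lambda\mu}^\nu$. Polytope formulas for $\mathfrak{sl}_3$, and conjecturally for $\mathfrak{sl}_4$, appear in [BKMW, RW]. Fei [Fei] recently obtained a lattice-point formula for all $n$, by constructing theta bases of conformal blocks through mirror symmetry. His inequalities are tropicalized Pfaffians on a half-spin cone.

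### 1.3. New results

For $\lambda,\mu\in\mathbb Z^n$ define the symmetric matrix
$$w(\lambda,\mu)_{ab}=\big|(\lambda_a-\mu_a)-(\lambda_b-\mu_b)\big|\qquad(1\le a,b\le n).$$
Matrices are compared entrywise.

**Theorem A.** *Fix $\pi\in\mathbb Z^n$ and $\nu\in\mathcal A$. There is a finite list $D^1,\dots,D^M$ of symmetric $n\times n$ matrices over $\mathbb Z\cup\{\infty\}$ such that, for all $\lambda,\mu\in\mathcal A$ with $\lambda+\mu=\pi$,*
$$N_{\lambda\mu}^\nu=\#\{m:\ w(\lambda,\mu)\le D^m\}.$$

**Corollary B (quantum Lam–Postnikov–Pylyavskyy inequalities).** *Let $\lambda,\mu,\lambda',\mu'\in\mathcal A$ satisfy $\lambda'+\mu'=\lambda+\mu$ and*
$$\min(\lambda_a-\lambda_b,\ \mu_a-\mu_b)\le\lambda'_a-\lambda'_b\le\max(\lambda_a-\lambda_b,\ \mu_a-\mu_b)\qquad(1\le a<b\le n).\tag{2}$$
*Then $s_{\lambda'}s_{\mu'}\ge s_\lambda s_\mu$ in $R$.*

Indeed, (2) says exactly that $w(\lambda',\mu')\le w(\lambda,\mu)$. Thus the inequality holds for Gromov–Witten invariants of every degree. For large $k$, Corollary B is Speyer's theorem. To my knowledge Corollary B is new for general $k$, and Theorem A is new even for Littlewood–Richardson coefficients. Section 6 gives further consequences.

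The proof uses an explicit rule for $N_{\lambda\mu}^\nu$. For an integer array $g(i,j)$, $0\le i\le j\le n$, put
$$e(i,j)=g(i,j)-g(i,j-1),\qquad d(i,j)=g(i,j)-g(i-1,j).$$
The array is a **skep** if
$$e(i,j)\ge e(i\pm1,j+1),\qquad d(i,j)\ge d(i+1,j\pm1),\qquad g(0,n)\ge g(1,n-1)\tag{3}$$
whenever both sides are defined. This is Speyer's definition, with his $g_{ab}$ equal to our $g(b,n-a)$.

Let $(\kappa_1,\dots,\kappa_{2n})=(\lambda_1,\mu_1,\dots,\lambda_n,\mu_n)$. The array has **boundary** $(\lambda,\mu;\nu)$ if
$$g(i,i)=\nu_1+\dots+\nu_i\quad(0\le i\le n),\qquad e(0,t)=\kappa_t,\quad d(t,n)=\kappa_{n+t}\quad(1\le t\le n).$$
Put $\gamma(i,j)=g(i+1,j)+g(i,j+1)-g(i,j)-g(i+1,j+1)$. Define $F(i,j)$ for $0\le i\le j\le n-1$ by $F(i,n-1)=e(i,n)$, by $F(i,i)=e(n-1,n)$, and otherwise by
$$F(i,j)=\max\{F(i+1,j+1),\ \gamma(i,j)+F(i+1,j),\ \gamma(i,j)+F(i,j+1)\}.\tag{4}$$
The **level** of the skep is
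$$\operatorname{lev}(g)=\lambda_1-\nu_n+F(0,1).$$
It does not depend on $k$.

**Theorem C.** *For $\lambda,\mu,\nu\in\mathcal A$, the coefficient $N_{\lambda\mu}^\nu$ is the number of skeps with boundary $(\lambda,\mu;\nu)$ and level at most $k$.*

For example, take $\lambda=\mu=(2,1,0)$ and $\nu=(3,2,1)$. The only free entry is $x=g(1,2)$. The inequalities (3) give $x\in\{4,5\}$, and the level is $7-x$. These are the two couplings of three adjoint representations of $\mathfrak{sl}_3$, which first appear at levels $3$ and $2$.

The existence of a lattice-point rule is due to Fei. We work on the same Pfaffian space, and I expect that Theorem C describes his polytope in other coordinates. What is new in Theorem C is the link with skeps and the direct proof, which uses no theorem of [Fei] or [Sp].

Several ideas are borrowed. Verifying a rule through the Pieri formula follows [KTW]. The intrinsic view of tropical points follows [GHK]. The Pfaffian form of the cube recurrence is from [HS]. Fixing an "even half" of the data is the strategy of [Sp].

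## 2. Valuations and logarithmic forms

Let $K$ be a finitely generated field over $\mathbb C$ of transcendence degree $r$. A *valuation* means a valuation $v:K^\times\to\mathbb Z$ that vanishes on $\mathbb C^\times$. It may be trivial or non-surjective, and $v(0)=\infty$.

If $v$ is nontrivial, choose a uniformizer $\varpi$ and let $\Bbbk$ be the residue field. The *leading term* of $u\varpi^m$, with $u$ a unit, is $\bar u\tau^m\in\Bbbk(\tau)$. If $v$ is trivial, each element is its own leading term.

Call a tuple $y$ of nonzero elements *$v$-independent* if its leading terms are algebraically independent over $\mathbb C$. Equivalently, $v$ is *monomial* in $y$: the value of a Laurent polynomial in $y$ is the minimum of the values of its monomials. Write $d\log y=\bigwedge_i dy_i/y_i$.

For a nonzero rational $r$-form $\omega$, define
$$\operatorname{Trop}(K,\omega)=\{v:\ v(\omega/d\log y)=0\text{ for some $v$-independent $r$-tuple }y\}.$$
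This set is preserved by every automorphism of $K/\mathbb C$ that sends $\omega$ to $\pm\omega$.

**Lemma 1.**

(a) *Let $y$ be a $v$-independent $r$-tuple and let $z\in(K^\times)^r$. Then $v(d\log z/d\log y)\ge0$, with equality if and only if $z$ is $v$-independent.*

(b) *Suppose $K=\mathbb C(x_1,\dots,x_r)$ and $\omega=\pm d\log x$. Then $\operatorname{Trop}(K,\omega)\cong\mathbb Z^r$ is the set of valuations that are monomial in $x$.*

(c) *In the setting of* (b), *suppose also that $K=K_0(z_1,\dots,z_m)$ is purely transcendental over $K_0$, and that $\omega=\omega_0\wedge d\log z$ for a top form $\omega_0$ of $K_0$. Then $\operatorname{Trop}(K,\omega)$ consists exactly of the Gauss extensions*
$$v\Big(\sum_a f_az^a\Big)=\min_a\big(v_0(f_a)+a\cdot b\big)\qquad(f_a\in K_0),$$
*where $v_0\in\operatorname{Trop}(K_0,\omega_0)$ and $b\in\mathbb Z^m$.*

*Proof.* (a) For trivial $v$ this is the Jacobian criterion. Otherwise $\Bbbk$ has transcendence degree $r-1$, so $v$ is a multiple of the order along a prime divisor on a normal model of $K$. Write $z_i=u_i\varpi^{m_i}$. Along that divisor, $d\log z$ has at most a simple pole, with residue
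$$\rho=\sum_i(-1)^{i-1}m_i\bigwedge_{j\ne i}d\log\bar u_j .$$
We also have $\bigwedge_i d\log(\bar u_i\tau^{m_i})=d\log\tau\wedge\rho$. So the pole is present exactly when $z$ is $v$-independent. Apply this to both $y$ and $z$.

(b) This is immediate from (a).

(c) Let $v_0\in\operatorname{Trop}(K_0,\omega_0)$, with a tuple $y$ as in the definition. The tuple $(y,z)$ shows that every Gauss extension of $v_0$ lies in $\operatorname{Trop}(K,\omega)$.

Conversely, let $v\in\operatorname{Trop}(K,\omega)$ and $v_0=v|_{K_0}$. Let $G\supset G_0$ be the fields generated by the leading terms of elements of $K$ and of $K_0$. If some elements of $K$ have leading terms algebraically independent over $G_0$, then $v$ satisfies the Gauss formula in them, so they are algebraically independent over $K_0$. Hence $\operatorname{trdeg}(G/G_0)\le m$. Since $\operatorname{trdeg}G=r$, there is a $v$-independent $(r-m)$-tuple $y$ in $K_0$, and its leading terms form a transcendence basis of $G_0$.

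Write $\omega=h\,d\log y\wedge d\log z$ with $h\in K_0^\times$. Part (a) for $v$, with independent tuple $x$, gives $v_0(h)\le0$. Part (a) for any Gauss extension of $v_0$, with independent tuple $(y,z)$, gives $v_0(h)\ge0$. Thus $v_0(h)=0$. It follows that $v_0\in\operatorname{Trop}(K_0,\omega_0)$ and that $(y,z)$ is $v$-independent. The leading terms of $z$ are therefore algebraically independent over $G_0$, so $v$ is a Gauss extension. ∎

## 3. Pfaffians and skeps

### 3.1. Two quadratic identities

Let $A_{ij}$ $(i<j)$, $\beta_i$ and $\alpha_i$ be indeterminates, with indices in $[1,n]$. Put
$$K_0=\mathbb C(A),\qquad K=K_0(\beta),\qquad L=K(\alpha).$$
In the exterior algebra on $\theta_1,\dots,\theta_n$, write $A=\sum_{i<j}A_{ij}\theta_i\theta_j$, $\beta=\sum\beta_i\theta_i$ and $\alpha=\sum\alpha_i\theta_i$. The substitution
$$\iota:(A,\beta,\alpha)\longmapsto(A+\alpha\beta,\ \alpha,\ \beta)$$
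is an involution of $L$ with Jacobian $\pm1$. A prime on an element of $L$ denotes its image under $\iota$. Set
$$P=\exp(A)(1+\beta),\qquad\text{so that}\qquad P'=\exp(A)(1+\alpha+\alpha\beta),\qquad \frac{\partial P'}{\partial\alpha_i}=\theta_iP.\tag{5}$$
Let $P_I$ be the coefficient of the increasing monomial $\theta_I$. Extend this notation antisymmetrically to words.

Border the skew matrix $A$ by two indices $\infty$ and $*$, with $A_{i\infty}=\beta_i$, $A_{i*}=\alpha_i$ and $A_{\infty*}=1$. Write $\langle u\rangle$ for the Pfaffian indexed by a word $u$. Then

- for $|u|$ even, $P_u=\langle u\rangle$ and $P'_u=\langle u\,\infty\,*\rangle$;
- for $|u|$ odd, $P_u=\langle u\,\infty\rangle$ and $P'_u=\langle u\,*\rangle$.

In particular $P_I\in K_0$ when $|I|$ is even. When $|I|$ is odd, $P_I$ is a $K_0$-linear form in $\beta$, and $P'_I$ is the same form evaluated at $\alpha$.

We recall the classical Pfaffian identities (see [Kn]):
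$$\langle u\rangle\langle uabcd\rangle=\langle uab\rangle\langle ucd\rangle-\langle uac\rangle\langle ubd\rangle+\langle uad\rangle\langle ubc\rangle\qquad(|u|\text{ even}),$$
$$\langle ua\rangle\langle ubcd\rangle-\langle ub\rangle\langle uacd\rangle+\langle uc\rangle\langle uabd\rangle-\langle ud\rangle\langle uabc\rangle=0\qquad(|u|\text{ odd}).$$
Take $(a,b,c,d)=(i,j,\infty,*)$ and move $i,j$ to the front. For either parity this gives
$$P'_{iu}P_{ju}-P_{iu}P'_{ju}=P'_{iju}P_u-P_{iju}P'_u .\tag{6}$$
Now put $B_I=-P_I$ if $|I|\equiv3\pmod4$, and $B_I=P_I$ otherwise. Taking $d=\infty$ gives the cube recurrence
$$B_{Iac}B_{Ib}=B_{Iab}B_{Ic}+B_{Ibc}B_{Ia}+B_IB_{Iabc}\qquad(a<b<c,\ \ a,b,c\notin I).\tag{7}$$
In (7), juxtaposition means union of sets.

### 3.2. Coordinates

Define a $2n$-periodic sequence of sets by $I_t=[1,t]$ and $I_{n+t}=[t+1,n]$ for $0\le t\le n$. Consecutive sets differ in one element, and $|I_t|\equiv t\pmod 2$. Let
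$$I_t^\sharp=I_{t-1}\,\triangle\, I_t\,\triangle\, I_{t+1},$$
where $\triangle$ is symmetric difference. The sets $I_{t-1},I_t,I_{t+1},I_t^\sharp$ form a square in the Boolean cube, with $I_t^\sharp$ opposite to $I_t$. Put
$$p_t=P_{I_t},\qquad p_t^\sharp=P_{I_t^\sharp},\qquad \eta_t=\frac{p_t^\sharp}{p_t},\qquad x_t=\frac{p_{t-1}}{p_t}.$$
Identity (6) for this square reads
$$p'_t\,p_t^\sharp-p_t\,(p_t^\sharp)'=\varepsilon_t\,(p'_{t+1}p_{t-1}-p_{t+1}p'_{t-1})\tag{8}$$
for some sign $\varepsilon_t=\pm1$. Finally, let $B(i,j)=B_{[i+1,j]}$, so that $B(i,i)=1$.

**Lemma 2.**

(a) *The $B(i,j)$ with $0\le i<j\le n$ freely generate the field $K$, and*
$$\omega:=\bigwedge_{i<j}d\log B(i,j)=\pm\frac{dA\wedge d\beta}{p_1p_2\cdots p_{2n}},$$
*where $dA=\bigwedge dA_{ij}$ and $d\beta=\bigwedge d\beta_i$.*

(b) *The $n$ linear forms $p_1,p_3,\dots,p_{2n-1}$ in $\beta$ are linearly independent over $K_0$.*

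*Proof.* (a) We have $B(i-1,i)=\beta_i$. For $i<j$, the polynomial $B(i-1,j)$ equals $\pm A_{ij}B(i,j-1)$ plus terms involving only $\beta$ and the $A_{ab}$ with $[a,b]\subsetneq[i,j]$. The change of variables is therefore triangular and birational. Its Jacobian is $\pm\prod_{1\le i<j\le n-1}B(i,j)$. The remaining coordinates are $\pm p_1,\dots,\pm p_{2n-1}$, and $p_{2n}=1$.

(b) For $|I|$ odd, the coefficient of $\beta_i$ in $P_I$ is $\pm\langle I\setminus i\rangle$ if $i\in I$, and zero otherwise. It suffices to prove independence after setting $A_{ij}=0$ for $i+1<j<n$. A Pfaffian is then nonzero exactly when its index set has a perfect matching in the following graph: the path $1,\dots,n-1$, with $n$ joined to every vertex.

For odd $t<n$, the form $P_{[1,t]}$ involves exactly $\beta_1,\beta_3,\dots,\beta_t$. So these forms span the same space as the $\beta_i$ with $i<n$ odd. Work modulo that space.

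The other forms are $P_{[s,n]}$ with $n-s$ even. For $s=n$ we get $\beta_n$. For $s<n$, let $i$ be the even element of $\{s,s+1\}$. Then $[s,n]\setminus i$ has a perfect matching: join the other element of $\{s,s+1\}$ to $n$, and pair the rest consecutively. So $\beta_i$ is the first remaining variable that occurs in $P_{[s,n]}$. These leading variables are distinct, which proves independence. ∎

### 3.3. The dictionary

Fix $\nu\in\mathcal A$. Define integers $\xi_t$ by
$$(\xi_1,\dots,\xi_{2n})=(\nu_1,\dots,\nu_n,0,\dots,0),\qquad \xi_{t+2n}=\xi_t-k,$$
and put $c_t=\xi_t-\xi_{t+1}$. The sequence $c_t$ is $2n$-periodic, and $c_0=k-\nu_1$. By Lemmas 1(b) and 2(a), the formula
$$g(i,j)=\nu_1+\dots+\nu_j-v(B(i,j))$$
identifies $\operatorname{Trop}(K,\omega)$ with the set of integer arrays satisfying $g(i,i)=\nu_1+\dots+\nu_i$.

**Proposition 3.** *The array $g$ is a skep with boundary $(\lambda,\mu;\nu)$ and level at most $k$ if and only if, for all $a$ and $t$,*
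$$\xi_{2a-1}+v(x_{2a-1})=\lambda_a,\qquad \xi_{2a}+v(x_{2a})=\mu_a,\qquad c_t+v(\eta_t)\ge0.\tag{9}$$

*Proof.* For $1\le t\le n$ we have $\xi_t+v(x_t)=e(0,t)$ and $\xi_{n+t}+v(x_{n+t})=d(t,n)$. This accounts for the boundary conditions.

We now write each $\pm\eta_t$ as a Laurent polynomial in the $B(i,j)$ with positive coefficients. Its valuation is then the minimum over its terms.

Let $1\le t\le n-1$. For $0\le i\le t-2$, apply (7) with $I=[i+2,t-1]$ and $(a,b,c)=(i+1,t,t+1)$, and divide by $B(i,t)B(i+1,t)$. The resulting equations telescope to
$$\pm\eta_t=\sum_{i=0}^{t-1}\frac{B(i,t-1)B(i+1,t+1)}{B(i,t)B(i+1,t)}+\sum_{i=0}^{t-2}\frac{B(i+1,t-1)B(i,t+1)}{B(i,t)B(i+1,t)} .$$
After adding $c_t=\nu_t-\nu_{t+1}$, the terms have values $e(i,t)-e(i+1,t+1)$ and $e(i+1,t)-e(i,t+1)$. These give the first family in (3).

Similarly, for $t+1\le j\le n-1$, apply (7) with $I=[t+2,j]$ and $(a,b,c)=(t,t+1,j+1)$. This gives
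$$\pm\eta_{n+t}=\sum_{j=t}^{n-1}\frac{B(t-1,j)B(t+1,j+1)}{B(t,j)B(t,j+1)}+\sum_{j=t+1}^{n-1}\frac{B(t+1,j)B(t-1,j+1)}{B(t,j)B(t,j+1)} .$$
Here $c_{n+t}=0$, and the terms have values $d(t,j)-d(t+1,j+1)$ and $d(t,j+1)-d(t+1,j)$. These give the second family in (3).

Next, $\pm\eta_n=B(1,n-1)/B(0,n)$, so $c_n+v(\eta_n)=g(0,n)-g(1,n-1)$.

It remains to treat $\eta_0=B_{\{1,n\}}$. For $0\le i\le j\le n-1$ put $f(i,j)=B_{[i+1,j]\cup\{n\}}/B(i,j)$. Then $f(i,n-1)=B(i,n)/B(i,n-1)$ and $f(i,i)=B(n-1,n)$. For $i<j\le n-2$, identity (7) with $I=[i+2,j]$ and $(a,b,c)=(i+1,j+1,n)$ gives
$$f(i,j)=f(i+1,j+1)+\frac{B(i+1,j)B(i,j+1)}{B(i,j)B(i+1,j+1)}\big(f(i+1,j)+f(i,j+1)\big).$$
So each $f(i,j)$ is a positive Laurent polynomial. The displayed fraction has value $-\gamma(i,j)$, and comparison with (4) shows that $F(i,j)=\nu_n-v(f(i,j))$. Since $\eta_0=B(0,1)f(0,1)$, we obtain $c_0+v(\eta_0)=k-\operatorname{lev}(g)$. ∎

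## 4. Proof of Theorem C

Keep $\nu$ fixed. For $\lambda,\mu\in\mathcal A$, let $T(\lambda,\mu)$ be the number of skeps with boundary $(\lambda,\mu;\nu)$ and level at most $k$. It vanishes unless $|\lambda|+|\mu|=|\nu|$.

### 4.1. The initial condition

**Lemma 4.** *$T(\lambda,\mu)$ is finite, and $T(\lambda,0)=\delta_{\lambda\nu}$.*

*Proof.* Iterating (3) along diagonals gives
$$e(i,j)\le\kappa_{j-i},\qquad d(i,j)\ge\kappa_{2n+i-j}.\tag{10}$$
The sum $\sum_je(i,j)=g(i,n)-g(i,i)$ is fixed by the boundary. So every $e(i,j)$ is bounded, and $T$ is finite.

For $1\le i<j\le n$ put
$$\Delta(i,j)=g(i-1,j)-g(i,j-1)=e(i,j)-d(i,j)=e(i-1,j)-d(i,j-1).$$
The inequalities in (3) with the minus sign say that $\Delta(i,j)\ge\Delta(i,j+1)$ and $\Delta(i+1,j)\ge\Delta(i,j)$. The last inequality in (3) says that $\Delta(1,n)\ge0$. Hence $\Delta\ge0$ everywhere.

Now let $\mu=0$, so that $\kappa_t=0$ for even $t$. Apply (10) to $e(i,j)-d(i,j)$ when $j-i$ is even, and to $e(i-1,j)-d(i,j-1)$ when $j-i$ is odd. In both cases $\Delta(i,j)\le0$. Thus $\Delta=0$, and
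$$g(i,j)=\kappa_1+\dots+\kappa_{i+j}.$$
The diagonal values force $\nu=\lambda$.

Conversely, suppose $\nu=\lambda$. This array is a skep because $\kappa_t\ge\kappa_{t+2}$. It has $\gamma(i,j)=\kappa_{i+j+1}-\kappa_{i+j+2}$, and downward induction in (4) gives $F(i,j)\le\kappa_{i+j+1}$. Hence $F(0,1)\le0$, and $\operatorname{lev}(g)\le\lambda_1-\lambda_n\le k$. ∎

### 4.2. The involution preserves a logarithmic form

**Lemma 5.** *The elements $x'_1,x'_3,\dots,x'_{2n-1}$ freely generate $L$ over $K$. The form*
$$\Omega=\omega\wedge\bigwedge_{t\ \mathrm{odd}}d\log x'_t$$
*satisfies $\iota^*\Omega=\pm\Omega$.*

*Proof.* By (5), every $p'_t$ is affine-linear in $\alpha$ over $K$. For even $t$ its value at $\alpha=0$ is $p_t\ne0$. For odd $t$, the $p'_t$ are independent linear forms in $\alpha$, by Lemma 2(b).

Hence the $n$ functions $y_t=1/x'_t=p'_t/p'_{t-1}$, for $t$ odd, have invertible differential at $\alpha=0$. They are therefore algebraically independent over $K$. The equations $p'_t=y_tp'_{t-1}$ form a linear system for $\alpha$. Its determinant is a polynomial in the $y_t$ that is nonzero at $y=0$. So $\alpha\in K(y)^n$, which proves the first claim.

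By Lemma 2(a),
$$\Omega=\pm\frac{\det(Z)\;dA\wedge d\beta\wedge d\alpha}{\prod_{t=1}^{2n}p_tp'_t},\qquad Z_{ti}=p'_t\frac{\partial p'_{t-1}}{\partial\alpha_i}-p'_{t-1}\frac{\partial p'_t}{\partial\alpha_i}\quad(t\text{ odd}).$$
It suffices to show that $\iota$ fixes each entry $Z_{ti}$. Write $\{I_{t-1},I_t\}=\{J,J\cup\{j\}\}$ and use $\partial P'/\partial\alpha_i=\theta_iP$.

- If $i\notin J\cup\{j\}$, then $Z_{ti}=0$.
- If $i=j$, then $Z_{ti}=\pm P_JP'_J$, which is $\iota$-invariant.
- If $i\in J$, let $u$ list $J\setminus i$. Then $Z_{ti}=\pm(P'_{iu}P_{ju}-P'_{iju}P_u)$, which is $\iota$-invariant by (6). ∎

### 4.3. The Pieri identity

**Proposition 6.** *For all $\lambda,\rho\in\mathcal A$,*
$$\sum_{\mu\prec\rho}T(\lambda,\mu)=\sum_{\mu\prec\lambda}T(\rho,\mu).$$

*Proof.* Dividing (8) by $p_tp'_t$ gives
$$\eta_t-\eta'_t=\varepsilon_t\Big(\frac{x_t}{x'_{t+1}}-\frac{x'_t}{x_{t+1}}\Big).$$
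So $\iota$ fixes each of the functions
$$W_t=\eta_t+\varepsilon_t\frac{x'_t}{x_{t+1}}\quad(t\text{ odd}),\qquad W_t=\eta_t-\varepsilon_t\frac{x_t}{x'_{t+1}}\quad(t\text{ even}).$$
Let $E(\lambda,\rho)$ be the set of $v\in\operatorname{Trop}(L,\Omega)$ such that, for all $a$ and $t$,
$$\xi_{2a-1}+v(x_{2a-1})=\lambda_a,\qquad \xi_{2a-1}+v(x'_{2a-1})=\rho_a,\qquad c_t+v(W_t)\ge0 .$$
By Lemma 5, the map $v\mapsto v\circ\iota$ is a bijection $E(\lambda,\rho)\to E(\rho,\lambda)$.

We now count $E(\lambda,\rho)$. By Lemmas 1(b) and 5, its elements are monomial in the $B(i,j)$ and the $x'_t$ with $t$ odd. The values on the latter are prescribed by $\rho$. So $v$ is determined by $v|_K\in\operatorname{Trop}(K,\omega)$. Put $\mu_a=\xi_{2a}+v(x_{2a})$.

In these coordinates the second summand of $W_t$ is a single monomial. It involves a primed variable, so it does not occur in $\eta_t$. Therefore
$$c_t+v(W_t)=\begin{cases}\min\big(c_t+v(\eta_t),\ \rho_a-\mu_a\big)&\text{if }t=2a-1,\\[2pt] \min\big(c_t+v(\eta_t),\ \mu_a-\rho_{a+1}\big)&\text{if }t=2a.\end{cases}$$
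Thus $v\in E(\lambda,\rho)$ exactly when $\mu\prec\rho$ and $v|_K$ satisfies (9). Note that $\mu\prec\rho$ implies $\mu\in\mathcal A$. By Proposition 3, $|E(\lambda,\rho)|=\sum_{\mu\prec\rho}T(\lambda,\mu)$. ∎

### 4.4. Conclusion

Regard $T$ as a bilinear form on $R$, with $T(s_\lambda,s_\mu)=T(\lambda,\mu)$.

By (1), multiplication by $\sigma_k$ permutes the basis, sending the loop $(\mu_a)$ to $(\mu_{a-1})$. So $\sigma_k$ is a unit. For $0\le r\le k$ put $h_r=\sigma_{k-r}\sigma_k^{-1}$. Then (1) gives
$$h_r\,s_\rho=\sum_{\mu\prec\rho,\ |\rho|-|\mu|=r}s_\mu .$$
Proposition 6 implies
$$T(s_\lambda,h_rs_\rho)=T(s_\rho,h_rs_\lambda)\qquad(0\le r\le k),$$
because both sides vanish unless $r=|\lambda|+|\rho|-|\nu|$. The case $r=0$ shows that $T$ is symmetric. Hence multiplication by each $h_r$ is self-adjoint for $T$.

The self-adjoint elements form a subring of the commutative ring $R$, and the inverse of a self-adjoint unit is self-adjoint. This subring contains $h_k=\sigma_k^{-1}$, hence all $\sigma_r$, and hence all Schubert classes by Giambelli. It also contains $q=\sigma_k\sigma_{(1^n)}$ and $q^{-1}$. So it is all of $R$. By Lemma 4,
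$$T(\lambda,\mu)=T(s_\lambda s_\mu,1)=\sum_\rho N_{\lambda\mu}^\rho\,T(\rho,0)=N_{\lambda\mu}^\nu .$$
This proves Theorem C. ∎

## 5. Proof of Theorem A

By Theorem C and Proposition 3, $N_{\lambda\mu}^\nu$ counts the $v\in\operatorname{Trop}(K,\omega)$ that satisfy (9). We recount them according to their restriction to $K_0$. In this section $s$ and $t$ run over $1,3,\dots,2n-1$.

**Step 1: separating the odd variables.** By Lemma 2(b), the $p_t$ freely generate $K$ over $K_0$. They are obtained from $\beta$ by a $K_0$-linear change of variables, and every $p_{2a}$ lies in $K_0$. So Lemma 2(a) gives
$$\omega=\omega_0\wedge\bigwedge_td\log p_t$$
for a top form $\omega_0$ of $K_0$. By Lemma 1(c), an element of $\operatorname{Trop}(K,\omega)$ is the Gauss extension determined by an arbitrary $v_0\in\operatorname{Trop}(K_0,\omega_0)$ and arbitrary integers $b_t=v(p_t)$. The numbers $b_{2a}:=v(p_{2a})$ and $v(\eta_{2a})$ depend only on $v_0$.

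**Step 2: a symmetric matrix.** Each $p_t^\sharp$ is a $K_0$-linear form in $\beta$. So there are unique $S_{ts}\in K_0$ with
$$\frac{\varepsilon_t\,p_t^\sharp}{p_{t-1}p_{t+1}}=\sum_sS_{ts}\,p_s .\tag{11}$$
Evaluating the same linear forms at $\alpha$ gives $\varepsilon_t(p_t^\sharp)'/(p_{t-1}p_{t+1})=\sum_sS_{ts}\,p'_s$. Dividing (8) by $\varepsilon_tp_{t-1}p_{t+1}$ therefore yields
$$\sum_sS_{ts}\,(p'_tp_s-p_tp'_s)=\frac{p'_{t+1}}{p_{t+1}}-\frac{p'_{t-1}}{p_{t-1}} .$$
Sum over $t$. The right side telescopes to zero by periodicity, so
$$\sum_{s,t}(S_{ts}-S_{st})\,p'_tp_s=0 .$$
The $2n$ elements $p_s,p'_t$ are algebraically independent over $K_0$. Hence $S_{ts}=S_{st}$.

**Step 3: the inequalities with odd index.** Put
$$m_t=c_t+b_{t-1}+b_{t+1},\qquad D_{ts}(v_0)=2v_0(S_{ts})+m_t+m_s .$$
The matrix $D(v_0)$ depends only on $v_0$, and it is symmetric by Step 2.

Suppose $v$ satisfies the two boundary conditions in (9). For $t=2a-1$ put $\delta_t=\lambda_a-\mu_a$. Then
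$$\delta_t=c_t+v(x_t)-v(x_{t+1})=m_t-2b_t .$$
The Gauss formula applied to (11) gives
$$c_t+v(\eta_t)=m_t-b_t+\min_s\big(v_0(S_{ts})+b_s\big)=\tfrac12\min_s\big(D_{ts}(v_0)-\delta_s+\delta_t\big).$$
Because $D(v_0)$ is symmetric, the inequalities in (9) with odd index are together equivalent to
$$|\delta_s-\delta_t|\le D_{ts}(v_0)\quad\text{for all }s,t.$$
After relabelling the index $2a-1$ as $a$, this says $w(\lambda,\mu)\le D(v_0)$.

**Step 4: counting.** Let $\mathcal L$ be the set of $v_0\in\operatorname{Trop}(K_0,\omega_0)$ such that
$$\xi_{2a-1}+\xi_{2a}+b_{2a-2}-b_{2a}=\pi_a,\qquad c_{2a}+v_0(\eta_{2a})\ge0\qquad(1\le a\le n).$$
This set depends on $\pi$, $\nu$ and $k$, but not on the splitting $\pi=\lambda+\mu$.

Every $v$ satisfying (9) restricts to an element of $\mathcal L$. Conversely, each $v_0\in\mathcal L$ has exactly one extension in $\operatorname{Trop}(K,\omega)$ that satisfies the boundary conditions in (9), namely the one with
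$$b_{2a-1}=\xi_{2a-1}+b_{2a-2}-\lambda_a .$$
By Step 3,
$$N_{\lambda\mu}^\nu=\#\{v_0\in\mathcal L:\ w(\lambda,\mu)\le D(v_0)\}.$$
The entries of $w(\lambda,\mu)$ are integers between $0$ and $2k$, so only finitely many such matrices occur. Each count is finite. After discarding the $v_0$ that are never counted, we are left with a finite list of matrices $D(v_0)$. This proves Theorem A, and with it Corollary B. ∎

## 6. Consequences

For partitions $\lambda,\mu$, let $\lambda\vee\mu$ and $\lambda\wedge\mu$ be the entrywise maximum and minimum. List all parts of $\lambda$ and $\mu$ in weakly decreasing order. Let $\mathrm{sort}_1$ and $\mathrm{sort}_2$ consist of the parts in odd and even positions.

**Corollary 7.** *For partitions $\lambda,\mu$ in the $n\times k$ box, each of the quantum products*
$$\sigma_{\lambda\vee\mu}\,\sigma_{\lambda\wedge\mu},\qquad \sigma_{\lceil(\lambda+\mu)/2\rceil}\,\sigma_{\lfloor(\lambda+\mu)/2\rfloor},\qquad \sigma_{\mathrm{sort}_1}\,\sigma_{\mathrm{sort}_2}$$
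*is $\ge\sigma_\lambda\sigma_\mu$ in $QH^*(\mathrm{Gr}(n,n+k))$.*

These are the quantum forms of the join–meet, Okounkov and Fomin–Fulton–Li–Poon inequalities for straight shapes.

*Proof.* The first operation replaces each $\lambda_a-\mu_a$ by its absolute value. The second replaces it by its residue in $\{0,1\}$ modulo $2$. Neither map increases distances in $\mathbb Z$, so Corollary B applies.

The third operation is the second one applied to the conjugate partitions. It follows from $\mathrm{Gr}(n,n+k)\cong\mathrm{Gr}(k,n+k)$ when $k\ge2$. For $k=1$ the product depends only on $|\lambda|+|\mu|$. ∎

Theorem A also gives inequalities involving more than two products.

**Corollary 8.** *Take four pairs $(\lambda^i,\mu^i)\in\mathcal A^2$ with the same sum, and put $w^i=w(\lambda^i,\mu^i)$. If $w^3\le\min(w^1,w^2)$ and $w^4\le\max(w^1,w^2)$ entrywise, then*
$$s_{\lambda^3}s_{\mu^3}+s_{\lambda^4}s_{\mu^4}\ \ge\ s_{\lambda^1}s_{\mu^1}+s_{\lambda^2}s_{\mu^2}.$$

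*Proof.* Fix $\nu$ and let $X_i=\{m:w^i\le D^m\}$. Then $X_1\cup X_2\subseteq X_3$ and $X_1\cap X_2\subseteq X_4$. ∎

Finally, let
$$\mathfrak A=\Big\{\lambda\in\mathbb R^n:\ \lambda_1\ge\dots\ge\lambda_n\ge\lambda_1-1,\ \sum_a\lambda_a=0\Big\}.$$
Let $C_\lambda\subset SU(n)$ be the conjugacy class with eigenvalues $e^{2\pi i\lambda_a}$.

**Corollary 9.** *If $\lambda,\mu,\lambda',\mu'\in\mathfrak A$ satisfy $\lambda'+\mu'=\lambda+\mu$ and* (2), *then $C_\lambda C_\mu\subseteq C_{\lambda'}C_{\mu'}$.*

*Proof.* We use the following known result [AW, Bel]. The set $\Gamma=\{(\lambda,\mu,\nu)\in\mathfrak A^3:C_\nu\subseteq C_\lambda C_\mu\}$ is a rational polytope. A rational triple lies in $\Gamma$ if and only if the level $k$ coefficient $N_{k\lambda,k\mu}^{k\nu}$ is nonzero for some $k$ that clears denominators.

Let $(\lambda,\mu,\nu)\in\Gamma$, and suppose first that all five vectors are rational. The conditions in Theorem C are homogeneous, so $k$ may be replaced by any positive multiple. We may thus assume that $k\lambda'$ and $k\mu'$ are integral. Corollary B then gives $(\lambda',\mu',\nu)\in\Gamma$.

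In general, the quintuples satisfying the hypotheses and $(\lambda,\mu,\nu)\in\Gamma$ form a finite union of rational polytopes. Rational points are dense in this set and $\Gamma$ is closed, so the conclusion follows. ∎
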